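# Uniqueness and non-uniqueness of categorified quantum groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every 2-category with adjoints that categorifies an idempotented quantum group and its bilinear form comes from the Khovanov–Lauda–Rouquier calculus. In finite type and characteristic zero we determine exactly when the categorification is unique.

**Contents.** 1. Introduction. 2. Categorifications and the bilinear form. 3. Strands with one label. 4. Strands with several labels. 5. The KLR relations. 6. Categorifications in finite type.

## 1 Introduction

In this paper we answer the question of whether the categorification of a quantum group is unique, using the diagrammatic spanning sets of [KL] and the presentation of Kac–Moody 2-categories in [Ro, Br].

Fix a Cartan datum $(I,\cdot)$, a weight lattice in which the simple roots $\alpha_i$ are linearly independent, and a field $\Bbbk$. Lusztig's idempotented quantum group [Lu] is a direct sum over the cosets of the root lattice. We fix one coset $\Lambda$ and write $\dot{\mathbf U}$ for the integral form of the corresponding summand.

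Crane and Frenkel [CF] proposed that $\dot{\mathbf U}$ should be categorified. Lauda [La1] did this for $\mathfrak{sl}_2$. Khovanov–Lauda [KL] and Rouquier [Ro] defined 2-categories in all types, and Brundan [Br] proved that their definitions agree. By [KL] for $\mathfrak{sl}_n$, and by Webster [We] in general, the resulting 2-category $\dot{\mathcal U}$ has the following properties in characteristic zero.

1. Its Grothendieck ring is $\dot{\mathbf U}$.
2. The 1-morphisms $E_i$ and $F_i$ are biadjoint up to shifts.
3. Its spaces of 2-morphisms are free over $\mathrm{END}(1_\lambda)$, with graded ranks given by Lusztig's bilinear form.

These properties do not mention generators or relations. We call any 2-category that has them a *categorification* (Definition 2.1). We assume nothing about how 2-morphisms compose. In particular, we do not assume that dots or crossings satisfy any relation, or that $\mathrm{END}(E_i1_\lambda)$ is commutative. The problem is to decide whether a categorification must be one of the Kac–Moody 2-categories $\dot{\mathcal U}_R(Q)$, which depend on a graded ring $R$ and parameters $Q$.

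The uniqueness theorems of Rouquier [Ro] and Losev–Webster [LW] concern representations and take the action of the KLR algebras as given. Lauda [La1, La2] used the bilinear form to find the relations for $\mathfrak{sl}_2$ once generating 2-morphisms have been chosen. Khovanov–Martinez–Zhou [KMZ] prove a uniqueness theorem for the positive half of $\mathfrak{sl}_2$, assuming an embedding in the nilHecke category.

The closest result is the rigidity theorem of Cautis [Ca], which follows [CKL, CL]. It produces a KLR action from isomorphisms of 1-morphisms, modulo an ideal of "transient" maps. It assumes a simply-laced Cartan datum, the vanishing of certain weight categories, and given degree two endomorphisms $\theta$ of $1_\lambda$ with a Lefschetz property. It does not apply to categorifications of $\dot{\mathbf U}$, where no weight vanishes. We will also see that $\theta$ need not exist.

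Our first theorem holds for every Cartan datum and every field.

**Theorem 1.1.** *Let $\mathcal K$ be a categorification. There is a categorification $\widetilde{\mathcal K}\supset\mathcal K$ with*
$$\mathrm{HOM}_{\widetilde{\mathcal K}}(X,Y)=\mathrm{HOM}_{\mathcal K}(X,Y)\otimes\Bbbk[t_i: i\in I],\qquad \deg t_i=i\cdot i,$$
*for all words $X,Y:\lambda\to\mu$ in the $E_i$ and $F_i$. For suitable $R$ and $Q$ there is a 2-functor $\dot{\mathcal U}_R(Q)\to\widetilde{\mathcal K}$ that fixes words and takes the dotted minimal diagrams from $X$ to $Y$ to a basis of $\mathrm{HOM}_{\widetilde{\mathcal K}}(X,Y)$ over $\mathrm{END}_{\widetilde{\mathcal K}}(1_\lambda)$.*

It follows that no categorification produces a new basis of $\dot{\mathbf U}$.

**Corollary 1.2.** *For every categorification $\mathcal K$ there are parameters $\bar Q$ over $\Bbbk$ and an isomorphism $K_0(\mathcal K)\cong K_0(\dot{\mathcal U}_\Bbbk(\bar Q))$ that fixes the classes of words and matches the classes of indecomposable 1-morphisms.*

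The variables $t_i$ cannot always be removed. In simply-laced finite type, let $R$ be a graded ring with a derivation $\nabla$ of degree $-2$. Extend $\nabla$ to $\dot{\mathcal U}\otimes R$ by sending every dot to the identity, and let $\dot{\mathcal U}^\nabla_R$ be the 2-category of invariants (Section 6.3).

**Theorem 1.3.** *Let $\operatorname{char}\Bbbk=0$, and let the Cartan datum be irreducible of finite type.*

*(a) If the datum is not simply-laced, or if $0\in\Lambda$, then every categorification is equivalent to some $\dot{\mathcal U}_R(Q)$.*

*(b) Otherwise, the categorifications are, up to equivalence, exactly the 2-categories $\dot{\mathcal U}_R^\nabla$.*

In $\dot{\mathcal U}$, the ring $\mathrm{END}(1_\lambda)$ has graded dimension $\pi=\prod_{i\in I}\prod_{m\ge1}(1-q^{m\,i\cdot i})^{-1}$.

**Corollary 1.4.** *Under the assumptions of Theorem 1.3, $\dot{\mathcal U}$ is the only categorification with $\operatorname{gdim}\mathrm{END}(1_\lambda)=\pi$ if and only if the datum is not simply-laced or $0\in\Lambda$.*

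For example, quantum $\mathfrak{sl}_2$ has only one categorification of this size on even weights. On odd weights it has others, and also a strictly smaller one that carries no action of the nilHecke algebras.

Theorem 1.1 is proved in Sections 3–5. Section 3 finds dots by a dimension count. Section 4 shows that their failure to slide through crossings commutes with all 2-morphisms, and absorbs it into the variables $t_i$. Section 5 derives the KLR relations. Theorem 1.3 is proved in Section 6.

Several techniques come from [Ca]. These are the definition of crossings as elements of lowest degree, the functional $\partial$ of Section 3.1, the use of mates to show that products of crossings are nonzero, and the successive rescaling of crossings. The derivation $\nabla$ on $\dot{\mathcal U}$ is due to Elias and Qi [EQ]; see also [GL].

## 2 Categorifications and the bilinear form

### 2.1 The form

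Put $d_i=i\cdot i/2$, $q_i=q^{d_i}$, $d_{ij}=-i\cdot j/d_i$ and $\lambda_i=\langle i,\lambda\rangle$. A *letter* is one of the symbols $E_i1_\lambda$, $F_i1_\lambda$. We picture it as an upward or downward strand labelled $i$, with the region $\lambda$ on its right. A *word* is a composable sequence of letters.

For words $X,Y:\lambda\to\mu$, the bilinear form is given by [KL, Theorem 2.7]:
$$\langle X,Y\rangle=\sum_D q^{\deg D}\prod_{\text{strands of }D}\frac1{1-q_i^2},\tag{2.1}$$
where $i$ is the label of the strand. There is one term for each matching of the endpoints that respects labels and orientations. Here $D$ is a fixed *minimal diagram* of the matching: no strand crosses itself, and no two strands cross twice.

A crossing of two upward or two downward strands has degree $-i\cdot j$, and a sideways crossing has degree $0$. A cup or cap on $F_iE_i1_\lambda$ has degree $d_i(1+\lambda_i)$, and one on $E_iF_i1_\lambda$ has degree $d_i(1-\lambda_i)$.

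A *dotted minimal diagram* is such a $D$ with any number of dots, each of degree $2d_i$, at a fixed place on each strand. Thus (2.1) counts dotted minimal diagrams by degree.

### 2.2 Definition

All 2-categories are strict. Their 2-morphisms form graded $\Bbbk$-vector spaces $\mathrm{HOM}(X,Y)$, and their 1-morphisms are closed under shifts, finite direct sums and direct summands. We write $\otimes$ for horizontal composition and use superscripts for degrees. A *graded ring* is a commutative graded $\Bbbk$-algebra $R=\Bbbk\oplus R^{>0}$ with finite-dimensional components.

**Definition 2.1.** A *categorification* is a 2-category $\mathcal K$ with object set $\Lambda$ and 1-morphisms $E_i1_\lambda:\lambda\to\lambda+\alpha_i$ and $F_i1_\lambda:\lambda\to\lambda-\alpha_i$, subject to the following conditions.

* **(C1)** Every 1-morphism is a summand of a finite sum of shifted words. Sending each word to its class extends to a $\mathbb Z[q,q^{-1}]$-algebra homomorphism $\dot{\mathbf U}\to K_0(\mathcal K)$.
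* **(C2)** Up to shifts, $F_i1_{\lambda+\alpha_i}$ is both left and right adjoint to $E_i1_\lambda$.
* **(C3)** $A_\lambda:=\mathrm{END}(1_\lambda)$ is a graded ring. For words $X,Y:\lambda\to\mu$, the graded $A_\lambda$-module $\mathrm{HOM}(X,Y)$ is free of graded rank $\langle X,Y\rangle$.

We do not need to assume that the map in (C1) is bijective. It is bijective in all examples constructed below.

### 2.3 The 2-categories $\dot{\mathcal U}_R(Q)$

*Parameters* over a graded ring $R$ are polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)\in R[u,v]$ with $Q_{ii}=0$. For $i\ne j$, the polynomial $Q_{ij}$ is homogeneous of degree $-2\,i\cdot j$, where $\deg u=2d_i$ and $\deg v=2d_j$. The coefficient $\ell_{ij}\in\Bbbk$ of $u^{d_{ij}}$ must be nonzero.

Following [Br, Definition 1.1], consider the $R$-linear 2-category generated by the letters and by the 2-morphisms
$$x:E_i\to E_i,\qquad \psi=\psi_{ij}:E_iE_j\to E_jE_i,\qquad \eta:1\to F_iE_i,\qquad\varepsilon:E_iF_i\to1.$$
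Numerical subscripts give the positions of strands, counted from the left. The relations are the zigzag identities for $\eta,\varepsilon$, the KLR relations on $E_iE_j$ and $E_iE_jE_k$,
$$\psi x_1-x_2\psi=\delta_{ij}=x_1\psi-\psi x_2,\tag{2.2}$$
$$\psi^2=Q_{ij}(x_1,x_2),\tag{2.3}$$
$$\psi_1\psi_2\psi_1-\psi_2\psi_1\psi_2=\delta_{ik}\,\frac{Q_{ij}(x_1,x_2)-Q_{ij}(x_3,x_2)}{x_1-x_3},\tag{2.4}$$
and the inversion relations. To state these, let
$$\sigma_{ij}=(1\otimes1\otimes\varepsilon)(1\otimes\psi_{ij}\otimes1)(\eta\otimes1\otimes1):E_jF_i\to F_iE_j.$$
The following maps must be invertible:
$$\begin{aligned}
&\sigma_{ij}&&\text{for } i\neq j,\\
&\big(\sigma_{ii},\ \varepsilon(x^k\otimes1)_{0\le k<\lambda_i}\big):E_iF_i1_\lambda\to F_iE_i1_\lambda\oplus1_\lambda^{\oplus\lambda_i}&&\text{for }\lambda_i\ge0,\\
&\big(\sigma_{ii},\ ((1\otimes x^k)\eta)_{0\le k<-\lambda_i}\big):E_iF_i1_\lambda\oplus1_\lambda^{\oplus-\lambda_i}\to F_iE_i1_\lambda&&\text{for }\lambda_i\le0 .
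\end{aligned}\tag{2.5}$$

Adding shifts, sums and summands gives $\dot{\mathcal U}_R(Q)$. By the main theorem of [Br], this is the diagrammatic 2-category of [KL, CL]. The 2-category $\dot{\mathcal U}$ has $R=\Bbbk$, with $Q_{ij}=u^{d_{ij}}+v^{d_{ji}}$ for adjacent $i,j$ and $Q_{ij}=1$ for other $i\ne j$. We use two known results.

* **Spanning theorem** ([KL, Proposition 3.11]; [BE, Section 8] for general parameters). The space $\mathrm{HOM}(X,Y)$ is spanned over $R$ by dotted minimal diagrams times monomials in bubbles in the rightmost region. There is one generating bubble of degree $2d_im$ for each $i$ and each $m\geq1$.
* **Nondegeneracy** [We, Theorem A]. If $\operatorname{char}\Bbbk=0$ and $R=\Bbbk$, this spanning set is a basis, and the Grothendieck ring is $\dot{\mathbf U}$.

### 2.4 First consequences of the axioms

From now on $\mathcal K$ is a categorification. Put $B_{i,\lambda}=\mathrm{END}(E_i1_\lambda)$.

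Taking mates shows that $\mathrm{HOM}(X,Y)$ is also free over the ring $A_\mu$ of its leftmost region. Applying this to a letter shows that $\operatorname{gdim}A_\lambda$ does not depend on $\lambda$, so the left and right ranks agree. The axioms are therefore preserved by three symmetries:

* reversing horizontal composition and negating weights;
* exchanging $E_i$ with $F_i$ and negating weights;
* reversing vertical composition.

The spaces of degree zero 2-morphisms are finite-dimensional, so the Krull–Schmidt theorem holds. Hence (C1) gives
$$\begin{gathered}E_jF_i\cong F_iE_j\quad(i\ne j),\\ E_iF_i1_\lambda\cong F_iE_i1_\lambda\oplus[\lambda_i]_i1_\lambda\quad(\lambda_i\ge0),\qquad F_iE_i1_\lambda\cong E_iF_i1_\lambda\oplus[-\lambda_i]_i1_\lambda\quad(\lambda_i\le0).\end{gathered}\tag{2.6}$$

Fix units and counits $\eta,\varepsilon$ as above for one adjunction, and $\eta':1\to E_iF_i$, $\varepsilon':F_iE_i\to1$ for the other. Each spans the lowest degree of its HOM space.

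By (2.1), the lowest degree of $\mathrm{HOM}(E_iE_j1_\lambda,E_jE_i1_\lambda)$ is $-i\cdot j$, and this component is one-dimensional. Choose a nonzero element $\psi_{ij}$ in it. Its mate $\sigma_{ij}$ spans $\mathrm{HOM}^0(E_jF_i,F_iE_j)$. Likewise,
$$\sigma'_{ij}=(\varepsilon'\otimes1\otimes1)(1\otimes\psi_{ji}\otimes1)(1\otimes1\otimes\eta')$$
spans $\mathrm{HOM}^0(F_iE_j,E_jF_i)$. So, up to nonzero scalars, $\sigma$ and $\sigma'$ are the components between $EF$ and $FE$ of the isomorphisms (2.6) and their inverses.

For $f:E_iX\to E_iY$, closing the left strand gives
$$\mathrm{Tr}(f)=(\varepsilon'\otimes1)(1\otimes f)(\eta\otimes1):X\to Y.$$
If $X$ has left weight $\mu$, this raises the degree by $2d_i(1+\mu_i)$. For $b\in B_{i,\mu}$ we write $\mathrm{tr}_\mu(b)\in A_\mu$ for the resulting loop.

If $\mu_i<0$, then a shift of $1_\mu$ is a summand of $F_iE_i1_\mu$, so $\mathrm{tr}_\mu(b)=1$ for some $b$. If $\mu_i>0$, the same holds for loops of the opposite orientation.

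**Lemma 2.2.** *For $b\in B_{i,\lambda}$, the following identity holds in $B_{j,\lambda}$:*
$$\mathrm{tr}_\lambda(b)=\kappa\,\mathrm{Tr}\big(\psi_{ji}(1\otimes b)\psi_{ij}\big)+\delta_{ij}\sum_{k=0}^{\lambda_i+1}y_k\,b\,y_k^*.\tag{2.7}$$
*Here $\kappa\in\Bbbk^\times$ and $y_k,y_k^*\in B_{i,\lambda}$ do not depend on $b$. The elements $y_k$ and $y_k^*$ have degrees $2d_ik$ and $2d_i(\lambda_i+1-k)$, and $\varepsilon(y_k^*y_l\otimes1)\eta'=\delta_{kl}$.*

*Proof.* By (2.6) and adjunction, the identity of $E_jF_i1_{\lambda+\alpha_i}$ has the form
$$\kappa\,\sigma'_{ij}\sigma_{ij}+\delta_{ij}\sum_k(y_k\otimes1)\,\eta'\varepsilon\,(y_k^*\otimes1).$$
Insert this on the first two strands of $(1\otimes\varepsilon')(1\otimes1\otimes b)(1\otimes\eta)$ and apply the zigzag identities. ∎

## 3 Strands with one label

In this section we fix $i$ and omit it from the notation. We write $\tau=\psi_{ii}$ and $\nu=\dim A_\lambda^{2d}$. Then $\dim B_\lambda^{2d}=\nu+1$. The elements of $B_\lambda^{2d}$ commute with one another, since $A_\lambda$ is central in $B_\lambda$.

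### 3.1 Two strands

**Lemma 3.1.** *Let $Y,Z$ be letters labelled $i$ that meet along a region $\mu$. Then $\mathrm{END}(Y)$ and $\mathrm{END}(Z)$ embed in $\mathrm{END}(YZ)$. Suppose that closing $Y$ or $Z$, decorated by some endomorphism, gives a nonzero element of $A_\mu$. Then $\mathrm{END}^{2d}(Y)+\mathrm{END}^{2d}(Z)$ has dimension $\nu+2$.*

*Proof.* Suppose $b\otimes1_Z=0$. The mate $\hat b:1_\mu\to Y^\vee Y$ then satisfies $\hat b\otimes1_Z=0$. By (2.6), $Y^\vee Y$ is a summand of the sum of $ZZ^\vee$ and shifts of $1_\mu$. The map $g\mapsto g\otimes1_Z$ is injective on $\mathrm{END}(1_\mu)$ by freeness, and on $\mathrm{HOM}(1_\mu,ZZ^\vee)$ by adjunction. Hence $b=0$. The other embedding is symmetric.

Now suppose that $Z$ decorated by $c$ closes to $r\ne0$, and that $b\otimes1=1\otimes b'$ in degree $2d$. Multiplying by $1\otimes c$ and closing $Z$ gives $rb\in A_\mu$. Since $\mathrm{END}(Y)$ has an $A_\mu$-basis in degrees $0,2d,4d,\dots$, we get $b\in A_\mu$. So the two subspaces meet exactly in $A_\mu^{2d}$. ∎

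**Lemma 3.2.** *There is an indecomposable $E^{(m)}1_\lambda$ with $E^m1_\lambda\cong[m]_i!\,E^{(m)}1_\lambda$. Its endomorphism algebra has graded dimension $\operatorname{gdim}A_\lambda/\prod_{k=1}^m(1-q^{2dk})$.*

*Proof.* By (C1), the graded multiplicity of each indecomposable in $E^m1_\lambda$ is divisible by $[m]_i!$. If it is nonzero, its extreme exponents differ by at least $dm(m-1)$. Isomorphisms between the extreme copies then give endomorphisms of degree at most $-dm(m-1)$. By (2.1), the space of such endomorphisms is one-dimensional. So only one indecomposable occurs, and its multiplicity is a shift of $[m]_i!$. The dimension formula follows from (2.1). ∎

Let $H=\mathrm{END}(E1_\mu E)$. By Lemma 3.2, $H=\mathrm{Mat}_2(S)$, where $S$ is nonnegatively graded, $S^0=\Bbbk$ and $\dim S^{2d}=\nu+1$. We may take $\tau$ to be the matrix unit $e_{12}$.

For $h\in H^{2d}$ we have $\tau h\tau=\partial(h)\tau$, where $\partial(h)=h_{21}\in\Bbbk$. The algebra $B_\mu$ acts on the left strand and $B_{\mu-\alpha}$ on the right one. Put
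$$W=B_\mu^{2d}+B_{\mu-\alpha}^{2d}\subset H.$$
The elements of $W$ commute with one another.

**Lemma 3.3.** *If $\mu_i\ge0$, then $\partial$ is nonzero on $B^{2d}_\mu$. If $\mu_i\le0$, then $\partial$ is nonzero on $B^{2d}_{\mu-\alpha}$.*

*Proof.* By symmetry, assume $\mu_i\ge0$. Taking mates identifies $B_\mu^{2d}\tau+\tau B_\mu^{2d}$ with
$$\big(\mathrm{END}^{2d}(F)+\mathrm{END}^{2d}(E)\big)\,\sigma\ \subset\ \mathrm{HOM}(EF1_\mu,\ F1_{\mu+\alpha}E).$$
The map $\sigma$ is a split epimorphism and $(\mu+\alpha)_i>0$. So this space has dimension $\nu+2$ by Lemma 3.1. If $\partial$ vanished on $B_\mu^{2d}$, the space would lie in $S^{2d}e_{12}$, which has dimension $\nu+1$. ∎

Call $\mu$ *regular* if $\dim W=\nu+2$. By Lemma 3.1, this holds if $\mu_i\neq0$ or $\mathrm{tr}_\mu\ne0$.

**Lemma 3.4.** *If $\mu$ is regular, there is $a\in W$ with $\partial(a)=2$ such that*
$$\tau w=s(w)\tau+\partial(w),\qquad s(w):=w-\partial(w)a,\qquad\text{for all }w\in W.\tag{3.1}$$

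*Proof.* Choose $x\in W$ with $\partial(x)=1$. The elements $\tau$ and $x\tau=x_{11}e_{12}+e_{22}$ generate $H$ as a right ideal. If $w\in W$ and $w\tau=0$, then $wx\tau=xw\tau=0$, so $w=0$. Counting dimensions, $w\mapsto w\tau$ is a bijection from $W$ to $S^{2d}e_{12}\oplus\Bbbk e_{22}$.

Hence $\tau x-1=x'\tau$ for some $x'\in W$, and $\partial(x')=-1$. Put $a=x-x'$. Then (3.1) holds for $w=x$. If $\partial(w)=0$, the $(2,1)$ entries of $wx=xw$ give $w_{11}=w_{22}$, so $\tau w=w\tau$. ∎

### 3.2 Three strands

On $E^m$, consider the span of the degree $2d$ endomorphisms of the individual strands. Define a functional $\partial_k$ on it by $\tau_kw\tau_k=\partial_k(w)\tau_k$. It vanishes on all strands other than $k$ and $k+1$. When the weight between these two strands is regular, we have $a_k$ and $s_k$, and (3.1) holds on the whole span.

**Lemma 3.5.** *On $E^3$ we have $\tau_2\tau_1\tau_2=c\,\tau_1\tau_2\tau_1\ne0$ for some $c\in\Bbbk^\times$. If both inner weights are regular, then $\partial_2(a_1)=-c$ and $\partial_1(a_2)=-c^{-1}$.*

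*Proof.* By Lemma 3.3 and symmetry, we may assume that $\partial_1(x)=1$ for some $x$ on the first strand. This $x$ commutes with $\tau_2$.

By Lemma 3.2, $\mathrm{END}(E^3)$ acts on the multiplicity space of $E^{(3)}$. This space is $V_3\oplus V_1\oplus V_{-1}\oplus V_{-3}$, with components of dimensions $1,2,2,1$. Each $\tau_k$ lowers the index by 2, and $x$ raises it by 2. The kernel of $\tau_k$ equals its image, because $e_{12}e_{21}+e_{21}e_{12}=1$. So each $\tau_k$ has a one-dimensional kernel in $V_1$ and in $V_{-1}$.

Let $0\ne v\in V_3$. Then $\tau_1x\tau_1v=\tau_1v\neq0$, while $\tau_1x\tau_2v=\tau_1\tau_2xv=0$. So the two kernels in $V_1$ are distinct.

Let $0\neq v'\in V_{-3}$. Then $\tau_1xv'=v'$ and $\tau_2xv'=0$. So the two kernels in $V_{-1}$ are distinct.

It follows that both triple products are nonzero on $v$. They are proportional by (2.1).

Now expand $\tau_2\tau_1\tau_2w\tau_1=c\,\tau_1\tau_2\tau_1w\tau_1$ using (3.1). This gives
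$$c\,\partial_1(w)=\partial_2(s_1s_2w)=-\partial_2(a_1)\,\partial_1(w)+\big(\partial_2(a_1)\partial_1(a_2)-1\big)\,\partial_2(w).$$
The functionals $\partial_1$ and $\partial_2$ are linearly independent, since $\partial_1(x)=1$, $\partial_2(x)=0$ and $\partial_2\ne0$. Comparing coefficients finishes the proof. ∎

**Lemma 3.6.** *Every weight is regular.*

*Proof.* Suppose $\mu$ is not regular. Then $\mu_i=0$, $\mathrm{tr}_\mu=0$, and $B_\mu^{2d}=B_{\mu-\alpha}^{2d}$ in $H$.

On $E^31_{\mu-\alpha}$, the functional $\partial_1$ vanishes on the third strand, and hence on the second. So at the regular weight $\mu+\alpha$, the kernel of $\partial$ in $W$ is $B_\mu^{2d}$. The element $a$ for that weight therefore lies in $2x+B^{2d}_\mu$, where $\partial(x)=1$.

On $E^31_\mu$ this element is $a_2$, and $\partial_1(a_2)=2\partial_1(x)$. Lemma 3.5 now shows that $2\ne0$ in $\Bbbk$.

Since $\tau^2=0$, formula (2.7) gives $\mathrm{tr}_\mu(1)=y_0y_0^*+y_1y_1^*$ in $B_\mu$. Here $y_0$ and $y_1^*$ are scalars. So the map $b\mapsto\varepsilon(b\otimes1)\eta'$ takes this element to $2\neq0$. This contradicts $\mathrm{tr}_\mu=0$. ∎

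Rescale the elements $\tau$ one after another along each $\alpha$-string so that $c=1$ everywhere. Then $(\partial_k(a_l))$ is the Cartan matrix of type $A$. Since $\partial_1(a_2)=-1$, each $B_\lambda^{2d}$ contains an element $x$ with
$$\tau(1\otimes x)\tau=-\tau\quad\text{on }E^21_\lambda.\tag{3.2}$$

### 3.3 Polynomial rings

Take $x$ as in (3.2). In $\mathrm{END}(E^m1_\lambda)$, let $z_m$ be $x$ on the last strand, and put $z_k=z_{k+1}+a_k$. Then
$$\partial_k(z_l)=\delta_{k,l}-\delta_{k+1,l},$$
and $s_k$ exchanges $z_k$ and $z_{k+1}$. So the $z_k$ and $\tau_k$ satisfy the nilHecke relations.

The operator
$$D_k(g)=\tau_kg\tau_kz_k-z_{k+1}\tau_kg\tau_k$$
acts on polynomials in the $z_l$ as the usual divided difference. Thus $D=D_1\cdots D_{m-1}$ satisfies
$$D(z_m^{m-1})=\pm1,\qquad D(z_m^k)=0\quad\text{for }k<m-1.\tag{3.3}$$

**Proposition 3.7.** *The algebra $B_\lambda$ is the polynomial ring $A_\lambda[x]$. It is also a polynomial ring over $A_{\lambda+\alpha}$ in one variable of degree $2d$.*

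*Proof.* If $x^{m-1}\in A_\lambda^{>0}B_\lambda$, then (3.3) gives $1\in A_\lambda^{>0}\mathrm{END}(E^m1_\lambda)$. This contradicts (C3). So the powers of $x$ are nonzero modulo $A_\lambda^{>0}$, and by (C3) they form a basis. The second statement follows by symmetry. ∎

Any element of degree $2d$ outside the chosen coefficient ring can serve as the variable.

**Lemma 3.8.** *If $r\in A_\mu$ and $r\,\mathrm{tr}_\mu(b)=0$ for all $b\in B_\mu$, then $r=0$.*

*Proof.* This is clear for $\mu_i<0$, so let $\mu_i\ge0$. Since $B_\mu$ is commutative, (2.7) and (3.2) give
$$\mathrm{tr}_\mu(x)-x\,\mathrm{tr}_\mu(1)=-\kappa\,\mathrm{Tr}(\tau).$$
Hence $r\,\mathrm{Tr}(\tau)=0$ in $B_\mu$.

The isomorphism $B_\mu\cong\mathrm{HOM}(EF1_{\mu+\alpha},1_{\mu+\alpha})$ takes $\mathrm{Tr}(\tau)$ to $\varepsilon'\sigma$. This is the lowest basis element of the direct summand $\mathrm{HOM}(FE1_{\mu+\alpha},1_{\mu+\alpha})\,\sigma$ given by (2.6). So $\mathrm{Tr}(\tau)$ is nonzero modulo $A^{>0}_{\mu+\alpha}$. Being homogeneous, it is a nonzero scalar times a monic polynomial over $A_{\mu+\alpha}$. It is therefore not a zero divisor, and $r=0$. ∎

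**Proposition 3.9.** *Let $Z$ be a letter with right weight $\mu$, and let $X,Y:\lambda\to\mu$ be words with arbitrary labels. The map*
$$\mathrm{END}(Z)\otimes_{A_\mu}\mathrm{HOM}(X,Y)\to\mathrm{HOM}(ZX,ZY)$$
*is injective.*

*Proof.* By symmetry, take $Z=E1_\mu$. If $1_E\otimes f=0$, then $\mathrm{tr}_\mu(b)f=0$ for all $b$. Freeness over $A_\mu$ and Lemma 3.8 give $f=0$.

Now suppose $\sum_{k<m}x^k\otimes f_k=0$. Add $m-1$ strands $E$ on the left and apply $D$. By (3.3) we obtain $1_{E^m}\otimes f_{m-1}=0$. So $f_{m-1}=0$, and we conclude by induction on $m$. ∎

## 4 Strands with several labels

For a word $X$, let $P(X)$ be the tensor product of the endomorphism rings of its letters, taken over the rings of the inner regions. It is a polynomial ring over the ring of the rightmost region. By Proposition 3.9, it embeds in $\mathrm{END}(X)$. If $X$ consists of two letters with different labels, then $P(X)=\mathrm{END}(X)$ by (2.1).

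### 4.1 Crossings

For $i\ne j$, put $\Psi=\psi_1\psi_2:E_iE_iE_j\to E_jE_iE_i$. Its mate $E_jF_iF_i\to F_iF_iE_j$ is a composite of two maps $\sigma_{ij}$, so it is invertible. The mates of $\Psi\tau_1$ and $\tau_2\Psi$ are composites of this isomorphism with the rotated $\tau$, so they are nonzero. By (2.1),
$$\Psi\tau_1=c\,\tau_2\Psi\ne0\qquad\text{for some }c\in\Bbbk^\times.\tag{4.1}$$

**Lemma 4.1.** *For $i\ne j$, the maps $p\mapsto\psi p$ and $p\mapsto p\psi$ are bijections from $P(E_iE_j1_\lambda)$ and $P(E_jE_i1_\lambda)$, respectively, onto $\mathrm{HOM}(E_iE_j1_\lambda,E_jE_i1_\lambda)$.*

*Proof.* Choose $x\in B_{i,\lambda}$ and $x'\in B_{i,\lambda+\alpha_j}$ satisfying (3.2). The space $\mathrm{HOM}(E_jF_i,F_iE_j)$ is free over $P(E_jF_i)$ with basis $\sigma_{ij}$. Taking mates, the elements $(1\otimes x)^k\psi$ form a basis of our space as a right $B_{j,\lambda}$-module. Hence
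$$\psi g=\beta\,(1\otimes x)\psi,\qquad g=x'\otimes1-1\otimes f,$$
for some $\beta\in\Bbbk$ and $f\in B_{j,\lambda}$.

If $\beta=0$, then $\Psi(1\otimes g)=0$. This gives
$$-\Psi\tau_1=\Psi\tau_1(1\otimes g)\tau_1=c\,\tau_2\Psi(1\otimes g)\tau_1=0,$$
contradicting (4.1). So $\beta\ne0$.

Now $\psi g^k=\beta^k(1\otimes x)^k\psi$ and $P(E_iE_j1_\lambda)=B_{j,\lambda}[g]$, which proves the first statement. The second follows by reversing vertical composition. ∎

We obtain ring isomorphisms $s:P(E_iE_j1_\lambda)\to P(E_jE_i1_\lambda)$ with $\psi p=s(p)\psi$. They fix the rings of the two outer regions.

**Lemma 4.2.** *For $i\neq j$, the element $\psi^2\in P(E_iE_j1_\lambda)$ is not a zero divisor, and $s^2=1$.*

*Proof.* By McCoy's theorem, a zero divisor in a polynomial ring over $A_\lambda$ is annihilated by some nonzero $r\in A_\lambda$. If $r\psi^2=0$, then (2.7) gives
$$r\,\mathrm{tr}_\lambda(b)=\kappa\,\mathrm{Tr}\big(r\psi^2s^{-1}(1\otimes b)\big)=0\qquad\text{for all }b\in B_{i,\lambda}.$$
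So $r=0$ by Lemma 3.8. Finally, $\psi^2p=s^2(p)\psi^2$ forces $s^2(p)=p$. ∎

Consequently, a product of crossings of differently labelled strands is not annihilated, on either side, by any nonzero element of $P$.

### 4.2 The action of the symmetric group

We have $P(E_i^m1_\lambda)=A_\lambda[z_1,\dots,z_m]$. Indeed, $\partial_1(a_2)\neq0$ shows that $a$ does not lie in the ring of its right strand, so the change of variables is triangular. Extend $s_k$ and $\partial_k$ to this ring as the transposition and the divided difference. On two strands, an element that commutes with $\tau$ is fixed by $s$. In particular, $s$ fixes the rings of both outer regions.

Call a word *positive* if it contains only letters $E_i$. Since all the maps $s$ fix the outer regions, they extend to isomorphisms $s_k:P(X)\to P(s_kX)$ for every positive word $X$. We have
$$\psi_kp=s_k(p)\psi_k+\partial_k(p).\tag{4.2}$$
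Here $\partial_k=0$ if the two labels differ, and $a_k\partial_k(p)=p-s_k(p)$ if they agree.

**Proposition 4.3.** *The $s_k$ satisfy the Coxeter relations of the symmetric group. The elements $\tau$ can be rescaled so that $\psi_1\psi_2\psi_1=\psi_2\psi_1\psi_2$ on all $E_iE_iE_j$ and $E_jE_iE_i$, and $s_1s_2\partial_1=\partial_2s_1s_2$ on $P(E_iE_iE_j)$.*

*Proof.* We know that $s_k^2=1$ and that distant $s_k$ commute. It is therefore enough to check the braid relation for one ordering of each triple of labels. For three equal labels it is clear. For three distinct labels, the two triple crossings are nonzero and proportional, so they induce the same isomorphism.

On $E_iE_iE_j$ with $i\ne j$, put $w=s_1s_2$. Computing $\Psi\tau_1p\tau_1$ in two ways using (4.1) gives
$$\big(w\partial_1(p)-c\,\partial_2w(p)\big)\Psi\tau_1=0.$$
By (3.1), $1=\tau_1y-s_1(y)\tau_1$ for any $y$ with $\partial_1(y)=1$. So an element of $P$ that annihilates $\Psi\tau_1$ on the left also annihilates $\Psi$, and is zero. Thus $w\partial_1=c\,\partial_2w$.

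Apply this to $s_1(p)=\partial_1(py)-\partial_1(p)y$. We get $ws_1=s_2w$, which is the braid relation. It follows that $w(a_1)=c^{-1}a_2$.

For fixed $i$, define $g_j(\lambda)\in\Bbbk^\times$ by $w(a_1)=g_j(\lambda)a_2$ on $E_iE_iE_j1_\lambda$. Then $g_i(\lambda)=1$. On $E_iE_iE_jE_k1_\lambda$, moving the first two strands to the right takes $a_1$ to $g_j(\lambda+\alpha_k)g_k(\lambda)\,a_3$. By the Coxeter relations, this scalar is symmetric in $j$ and $k$.

So $g$ is a 1-cocycle on the cubical complex with vertex set $\Lambda\cong\mathbb Z^I$. This complex is contractible, so we can rescale the $\tau$ to make $g=1$. The scalars in Lemma 3.5 and (4.1) are then equal to 1.

The same computation applies to $\psi_2\psi_1:E_jE_iE_i\to E_iE_iE_j$. Its scalar is 1 because $w^{-1}(a_2)=a_1$. ∎

We keep this normalization. Choose elements $x_{i,\lambda}\in B_{i,\lambda}$ satisfying (3.2).

For a positive word $X$ of length $m$, let $z_m\in P(X)$ be the chosen element on the last strand. Put $z_k=w^{-1}(z_m)$ for any permutation $w$ with $w(k)=m$. This is well defined because $S_{m-1}$ fixes $z_m$. By construction, the symmetric group permutes the $z_k$.

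On $E_iE_j1_\lambda$, degree considerations give
$$z_1=\beta\,x_{i,\lambda+\alpha_j}\otimes1-1\otimes\xi^i_{j,\lambda},\qquad\beta\in\Bbbk,\quad\xi^i_{j,\lambda}\in B_{j,\lambda}^{2d_i}.$$
On $E_iE_iE_j1_\lambda$, Proposition 4.3 gives $-\beta=\partial_1(z_2)=\partial_2(z_3)=-1$. So $\beta=1$.

For a positive word $X:\lambda\to\mu$, let $\xi^i_X\in P(X)$ be the sum of the elements $\xi^i$ on its letters. Induction on the length gives
$$z_1=x_{i,\mu}\otimes1-1\otimes\xi_X^i\qquad\text{on }E_iX.\tag{4.3}$$
Hence $P(X)=A_\lambda[z_1,\dots,z_m]$.

Permutations of the strands of $X$ fix both $z_1$ and $x_{i,\mu}\otimes1$ in (4.3). So $s_k(\xi_X^i)=\xi^i_{s_kX}$. Since $a_k=z_k-z_{k+1}$ is not a zero divisor, (4.2) yields
$$\psi_k\,\xi^i_X=\xi^i_{s_kX}\,\psi_k.\tag{4.4}$$

### 4.3 Generators for 2-morphisms

For each permutation $w$, choose a reduced expression, and let $\psi_w$ be the corresponding product of crossings.

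**Proposition 4.4.** *For positive words $X$ and $Y$, the elements $\psi_w$ with $wX=Y$ form a basis of $\mathrm{HOM}(X,Y)$ as a left $P(Y)$-module.*

*Proof.* By (2.1), it is enough to prove linear independence. Suppose $\sum_up_u\psi_u=0$, and let $w$ have maximal length among the permutations with $p_w\ne0$.

For each $u\ne w$, choose $k$ with $u(k)\ne w(k)$, and put $L_u(f)=fz_k-z_{u(k)}f$. These operators commute and are left $P(Y)$-linear. By (4.2), $L_u$ takes a product of crossings with underlying permutation $u$ into the $P(Y)$-span of shorter products. So a sufficiently high power $L$ of $\prod_{u\ne w}L_u$ kills all products shorter than $\psi_w$, and all the other terms of our relation.

We now use the standard intertwiners. Put $\varphi_k=\psi_k$ for different labels, and $\varphi_k=a_k\psi_k-1$ for equal labels. Then $\varphi_kp=s_k(p)\varphi_k$, and $\varphi_k^2$ is $\psi_k^2$ or $1$, respectively. The product $\varphi_w$ equals $\zeta\psi_w$ plus shorter terms, for some $\zeta\in P(Y)$. Therefore $p_wL(\varphi_w)=0$.

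But $L(\varphi_w)$ is $\varphi_w$ times a product of differences of distinct variables $z_k$. Composing with the reversed product of the $\varphi_k$, we find that $p_w$ annihilates a non-zero-divisor of $P(Y)$. This is a contradiction. ∎

**Lemma 4.5.** *The maps (2.5) are invertible in $\mathcal K$, provided that $x$ is a polynomial variable over $A_\lambda$.*

*Proof.* For $i\ne j$ this was shown in Section 2.4. For $\lambda_i\ge0$, the isomorphism (2.6) can be written as $(\sigma_{ii},\varepsilon(y_k^*\otimes1))$. Each $y_k^*$ is an $A_\lambda$-combination of $1,x,\dots,x^{\lambda_i-1}$. So this isomorphism factors through the map (2.5). That map is then a split monomorphism between isomorphic objects, and is invertible by Krull–Schmidt. The case $\lambda_i\le0$ is dual. ∎

**Proposition 4.6.** *Under sums and the two compositions, all 2-morphisms between words are generated by the rings $A_\lambda$ and $B_{i,\lambda}$, the crossings, $\eta$, $\varepsilon$, and the entries of the inverses in Lemma 4.5.*

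*Proof.* Using Lemma 4.5 repeatedly, the source of a 2-morphism is a retract of a sum of words $E\cdots EF\cdots F$. Its target is a retract of a sum of words $F\cdots FE\cdots E$. The maps exhibiting these retracts are built from the listed generators.

A 2-morphism $E\cdots EF\cdots F\to F\cdots FE\cdots E$ is the mate, with respect to $\eta$ and $\varepsilon$, of a 2-morphism between positive words. Now apply Proposition 4.4. ∎

### 4.4 The 2-category $\widetilde{\mathcal K}$

On a letter $F_j$, define $\xi^i$ as minus the mate of $\xi^i$ on $E_j$, with respect to $\eta$ and $\varepsilon$. Extend it to all words by
$$\xi^i_{XY}=\xi^i_X\otimes1+1\otimes\xi^i_Y,\qquad\xi^i_{1_\lambda}=0.$$

**Proposition 4.7.** *Every 2-morphism $f:X\to Y$ between words satisfies $f\xi^i_X=\xi^i_Yf$.*

*Proof.* The property is preserved by sums and by both compositions. It holds for $A_\lambda$ and $B_{j,\lambda}$ by commutativity, for crossings by (4.4), and for $\eta$ and $\varepsilon$ by definition. It therefore holds for the maps (2.5), and hence for their inverses. Apply Proposition 4.6. ∎

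For words $X,Y$, put $\mathrm{HOM}_{\widetilde{\mathcal K}}(X,Y)=\mathrm{HOM}_{\mathcal K}(X,Y)[t_i:i\in I]$. Vertical composition is $\Bbbk[t]$-linear. We think of the $t_i$ as lying in the rightmost region. Moving $t_i$ from the left of a word $Z$ to its right replaces it by $t_i+\xi_Z^i$. Precisely, for $g:Z\to Z'$ we set
$$\big(f\,p(t)\big)\otimes\big(g\,p'(t)\big)=\big(f\otimes g\,p(t+\xi_Z)\big)\,p'(t).$$
This is associative because $\xi$ is additive. The interchange law follows from Proposition 4.7. After adding shifts, sums and summands, we obtain a 2-category $\widetilde{\mathcal K}$. It inherits (C1)–(C3) from $\mathcal K$.

**Definition 4.8.** A categorification is *dotted* if the crossings $\psi_{ij}$ and elements $x\in\mathrm{END}^{2d_i}(E_i1_\lambda)$ can be chosen so that (2.2) holds for all $i$, $j$ and $\lambda$.

**Proposition 4.9.** *The categorification $\widetilde{\mathcal K}$ is dotted.*

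*Proof.* Put $x=x_{i,\lambda}-t_i$. On $E_iE_j1_\lambda$, formula (4.3) gives $x_1=z_1-t_i$ and $x_2=z_2-t_j$. Now (2.2) follows from (4.2). ∎

## 5 The KLR relations

In Sections 5.1 and 5.2, $\mathcal K$ is dotted. Then $a_k=x_k-x_{k+1}$, and the $s_k$ permute the dots $x_k$. So the normalizations of Proposition 4.3 already hold. By (2.2), a dot lies in neither adjacent ring $A$, so it is a polynomial variable over each of them.

Let $R$ be the *ring of scalars* of $\mathcal K$. Its homogeneous elements are the families $(r_\lambda\in A_\lambda)$ with $r_{\lambda+\alpha_j}=r_\lambda$ in $B_{j,\lambda}$ for all $j$ and $\lambda$. It embeds in each $A_\lambda$, and $\mathcal K$ is $R$-linear.

We fix a total order on $I$, and write $\sim$ for equality up to a factor in $\Bbbk^\times$.

### 5.1 The quadratic relation

For $i\ne j$, write $\psi^2=Q^\lambda_{ij}(x_1,x_2)$ on $E_iE_j1_\lambda$, with $Q_{ij}^\lambda\in A_\lambda[u,v]$. Computing $\psi^3$ in two ways gives $Q^\lambda_{ij}(u,v)=Q^\lambda_{ji}(v,u)$.

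**Lemma 5.1.** *The coefficient of $u^{d_{ij}}$ in $Q_{ij}^\lambda$ is nonzero. For every $k$, we have $Q_{ij}^{\lambda+\alpha_k}\sim Q_{ij}^\lambda$ in $B_{k,\lambda}[u,v]$.*

*Proof.* First suppose $\lambda_i=-n<0$. Choose $b$ of degree $2d_i(n-1)$ with $\mathrm{tr}_\lambda(b)=1$. By (2.7),
$$\mathrm{Tr}\big(Q^\lambda_{ij}(x_1,x_2)\,s(1\otimes b)\big)\ne0.$$
The map $\mathrm{Tr}$ is $B_{j,\lambda}$-linear, and for degree reasons it kills $x_1^l$ when $l<n-1+d_{ij}$. The two factors have degrees at most $d_{ij}$ and $n-1$ in $x_1$. This proves the first claim when $\lambda_i<0$.

Next suppose the first claim holds for $Q=Q^\lambda_{ij}$. Let $Q'(u,v;x)$ be the image of $Q_{ij}^{\lambda+\alpha_i}$ in $B_{i,\lambda}[u,v]=A_\lambda[u,v,x]$. By Proposition 4.3, the element $\psi_2\psi_1^2\psi_2$ on $E_iE_iE_j1_\lambda$ commutes with $\tau_1$. It is therefore symmetric in $x_1,x_2$:
$$Q'(x_1,x_3;x_2)\,Q(x_2,x_3)=Q'(x_2,x_3;x_1)\,Q(x_1,x_3).$$
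The polynomial $Q(x_1,x_3)$ is monic in $x_1$ up to a scalar. The factor $Q(x_2,x_3)$ does not involve $x_1$ and is not a zero divisor. Division with remainder shows that $Q(x_1,x_3)$ divides $Q'(x_1,x_3;x_2)$.

Both are nonzero and have the same degree, so $Q'\sim Q$. By induction on $\lambda_i$, we obtain the first claim for all $\lambda$ and the second for $k=i$. Exchanging $i$ and $j$ gives the case $k=j$.

Finally, let $k\ne i,j$. The two triple crossings are proportional, so $\psi_1\psi_2\,\psi_1^2\sim\psi_2^2\,\psi_1\psi_2$ on $E_iE_jE_k1_\lambda$. Moving the polynomials to the right of $\psi_1\psi_2$ and cancelling it gives the claim. ∎

For $i<j$, rescale $\psi_{ij}$ at each weight so that the coefficient of $u^{d_{ij}}$ is 1. By Lemma 5.1, the $Q^\lambda_{ij}$ now define parameters $Q_{ij}\in R[u,v]$, and (2.3) holds.

### 5.2 The cubic relation

For $i<j<k$, define $\beta_{ijk}(\lambda)\in\Bbbk^\times$ by
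$$\psi_1\psi_2\psi_1=\beta_{ijk}(\lambda)\,\psi_2\psi_1\psi_2\qquad\text{on }E_iE_jE_k1_\lambda.$$
This is a 3-cochain on the cubical complex of $\Lambda$.

Consider the longest permutation of four strands with distinct increasing labels. Up to commuting distant crossings, its reduced expressions form a cycle of eight braid moves. There is one move for each facet of a 4-cube, and opposite facets contribute with opposite exponents. All these products of crossings are nonzero, so $\beta$ is a cocycle.

Multiplying $\psi_{ij}$ at $\lambda$ by a scalar $g_{ij}(\lambda)$, and $\psi_{ji}$ by its inverse, changes $\beta$ by the coboundary of $g$. It preserves all relations obtained so far. Since the complex is contractible, we may assume $\beta=1$.

Now take any ordering $X$ of three distinct labels, and put $\Delta=\psi_1\psi_2\psi_1-\psi_2\psi_1\psi_2$. If $\Delta=0$ on $s_2X$, then on $X$ we have
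$$\psi_1\Delta=\psi_1^2\,\psi_2\psi_1-\psi_2\psi_1\,\psi_2^2=0,$$
because the coefficients of $Q$ are scalars. Multiplying by $\psi_1$ and using Proposition 4.4 and Lemma 4.2 gives $\Delta=0$ on $X$. The same argument works with the indices 1 and 2 exchanged. So (2.4) holds for all triples of distinct labels.

By Proposition 4.3, only $E_iE_jE_i$ with $i\ne j$ remains. Using the relation on $E_iE_iE_j$, we compute
$$\psi_1\Delta=\big(Q_{ij}(x_2,x_1)\,\tau_2-\tau_2\,Q_{ij}(x_3,x_1)\big)\psi_1=\psi_1\,\frac{Q_{ij}(x_1,x_2)-Q_{ij}(x_3,x_2)}{x_1-x_3}.$$
Cancelling $\psi_1$ as before proves (2.4).

### 5.3 The 2-functor $\Phi$

**Theorem 5.2.** *Let $\mathcal K$ be a dotted categorification with ring of scalars $R$. There is a 2-functor $\Phi:\dot{\mathcal U}_R(Q)\to\mathcal K$ that fixes words and takes the dotted minimal diagrams to an $A_\lambda$-basis of each $\mathrm{HOM}(X,Y)$.*

*Proof.* We have verified (2.2)–(2.4), and Lemma 4.5 gives (2.5). So $\Phi$ exists.

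Consider the span of the image of $\Phi$ over the ring of the rightmost region. It is closed under both compositions, because the endomorphism ring of each letter is generated by its dot and the ring on its right. By Proposition 4.6, it contains every 2-morphism.

By the spanning theorem, the dotted minimal diagrams therefore span $\mathrm{HOM}(X,Y)$ over $A_\lambda$. By (2.1) and (C3), they form a basis. ∎

Theorem 1.1 follows from Proposition 4.9 and Theorem 5.2.

*Proof of Corollary 1.2.* Let $\overline{\mathcal K}(\lambda,\mu)$ be the category of words with morphism spaces $\mathrm{HOM}/A_\lambda^{>0}\mathrm{HOM}$. The graded spaces $\mathrm{END}(X)$ are bounded below, so the degree zero part of $A_\lambda^{>0}\mathrm{END}(X)$ is a nilpotent ideal. Hence idempotents and isomorphisms lift. So $\overline{\mathcal K}(\lambda,\mu)$ determines the indecomposables and the Grothendieck group of $\mathcal K(\lambda,\mu)$.

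The quotients for $\mathcal K$ and $\widetilde{\mathcal K}$ coincide. So do the quotients for $\dot{\mathcal U}_R(Q)$ and $\dot{\mathcal U}_\Bbbk(\bar Q)$, where $\bar Q$ is the reduction of $Q$ modulo $R^{>0}$. On these quotients $\Phi$ takes a spanning set to a basis, so it is an isomorphism. ∎

## 6 Categorifications in finite type

In this section $\operatorname{char}\Bbbk=0$, and the Cartan datum is irreducible of finite type with $\min_i d_i=1$.

### 6.1 Endomorphisms of $1_\lambda$

**Proposition 6.1.** *If $\mathcal K$ is dotted, then $\Phi$ is an equivalence and $\operatorname{gdim}A_\lambda=\pi\cdot\operatorname{gdim}R$.*

*Proof.* We construct commuting derivations of $A_\lambda$ and show that the bubbles provide dual coordinates.

*Step 1: derivations.* Let $T_j^\lambda(x):A_{\lambda+\alpha_j}\to B_{j,\lambda}=A_\lambda[x]$ be the inclusion. The map $T_j^\lambda(0)$ is an isomorphism, because $x$ is a variable over both rings. Since $s$ fixes the outer regions and exchanges the dots,
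$$T_k^\lambda(y)\,T_j^{\lambda+\alpha_k}(x)=T_j^\lambda(x)\,T_k^{\lambda+\alpha_j}(y).$$
Setting $x=y=0$ lets us identify all the $A_\lambda$ with a single ring $A$. Setting $y=0$ then shows that $T_j(x)$ does not depend on $\lambda$.

Write $\log T_j(x)=\sum_{k\ge1}x^kD_{j,k}$. The $D_{j,k}$ are commuting derivations of $A$ of degree $-2d_jk$, and their common kernel is $R$.

*Step 2: bubble slides.* We use generating functions, as in [BSW]. For $\mu_i<0$, the series $O_{i,\mu}(u)=\mathrm{tr}_\mu\big((u-x)^{-1}\big)$ has leading term $\sim u^{\mu_i}$. Fix $\lambda$ with $\lambda_i\le-3$ for all $i$. We claim that in $B_{j,\lambda}$,
$$O_{i,\lambda}(u)\sim\begin{cases}Q_{ij}(u,x)\,O_{i,\lambda+\alpha_j}(u)&\text{if }j\ne i,\\(u-x)^{-2}\,O_{i,\lambda+\alpha_i}(u)&\text{if }j=i.\end{cases}\tag{6.1}$$

For $j\ne i$, formula (2.7) gives $O_{i,\lambda}\sim\mathrm{Tr}\big(Q_{ij}(x_1,x_2)(u-x_1)^{-1}\big)$. This trace differs from the right side of (6.1) by a polynomial in $u$. Both contain only negative powers of $u$, so they agree.

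For $j=i$, the sum in (2.7) is empty, and $\mathrm{Tr}(\tau)=0$ for degree reasons. Put $G=(u-x_1)^{-1}(u-x_2)^{-1}$. The claim follows from the nilHecke identities
$$\tau(u-x_2)^{-1}\tau=-G\tau,\qquad(u-x_1)^{-1}\tau=\tau(u-x_2)^{-1}+G.$$

*Step 3: dual coordinates.* Divide $O_{i,\lambda}$ by its leading term and take the logarithm. Let $b_{i,m}\in A^{2d_im}$ be the coefficient of $u^{-m}$. By (6.1), $D_{j,k}(b_{i,m})$ is the coefficient of $x^ku^{-m}$ in
$$2\log(1-x/u)\quad\text{if }j=i,\qquad\qquad-\log\frac{Q_{ij}(u,x)}{\ell_{ij}u^{d_{ij}}}\quad\text{if }j\ne i.$$
This is an element of $R$ of degree $2(d_im-d_jk)$. So the matrix $(D_{j,k}b_{i,m})$ is block triangular.

The diagonal block with $d_im=d_jk=N$ is indexed by the $i$ with $d_i\mid N$. Modulo $R^{>0}$ we have $Q_{ij}=\ell_{ij}u^{d_{ij}}+\ell_{ji}v^{d_{ji}}$ for adjacent $i,j$. Multiply row $i$ of the block by $-N/d_i$. The diagonal entries become 2, and the entry for adjacent $i,j$ becomes
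$$-d_{ij}\,(-\ell_{ji}/\ell_{ij})^{N/\max(d_i,d_j)}.$$
All other entries vanish. The Dynkin diagram is a tree, so the determinant depends only on the diagonal entries and on the products $d_{ij}d_{ji}$ of opposite entries. It is therefore a principal minor of the Cartan matrix, and is nonzero.

Hence there are homogeneous $R$-linear combinations $b'_{i,m}$ of the $b$'s with $D_{j,k}(b'_{i,m})=\delta_{ij}\delta_{mk}$. By Taylor's formula, $A$ is the polynomial ring over $R$ in the $b'_{i,m}$. This gives the formula for $\operatorname{gdim}A$. It also shows that $\Phi$ maps onto $A_\lambda$ for our chosen $\lambda$.

*Step 4: conclusion.* Let $A'_\mu\subset A_\mu$ be the image of $\Phi$. By the spanning theorem for $E_j$ and $F_j$, the image of $\Phi$ in $B_{j,\mu}$ equals both $A'_\mu[x]$ and $A'_{\mu+\alpha_j}[x]$. So $\operatorname{gdim}A'_\mu$ is constant, and $A'_\mu=A_\mu$ for all $\mu$.

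By Theorem 5.2, $\Phi$ is surjective on 2-morphisms. It is injective because the spanning set of its source is counted by $\pi\cdot\operatorname{gdim}R\cdot\langle X,Y\rangle=\operatorname{gdim}\mathrm{HOM}_{\mathcal K}(X,Y)$. ∎

### 6.2 Existence of dots

Let $\mathcal K$ be any categorification, and let $\widetilde R$ be the ring of scalars of $\widetilde{\mathcal K}$. The operators $\nabla_l=-\partial/\partial t_l$ are derivations for both compositions in $\widetilde{\mathcal K}$. They preserve $\widetilde R$, and their common kernel is $\mathcal K$. On a strand labelled $i$, we have $\nabla_l(x)=\delta_{li}$.

Suppose we find homogeneous $r_i\in\widetilde R$ with
$$\nabla_l(r_i)=\delta_{li}\qquad\text{for all }l.\tag{6.2}$$
Then the elements $x-r_i$ lie in $\mathcal K$ and satisfy (2.2), so $\mathcal K$ is dotted.

The crossings lie in $\mathcal K$. Applying $\nabla_l$ to (2.3) therefore gives
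$$\nabla_lQ_{ij}+\delta_{li}\frac{\partial Q_{ij}}{\partial u}+\delta_{lj}\frac{\partial Q_{ij}}{\partial v}=0,\tag{6.3}$$
where $\nabla_l$ acts on the coefficients. If $d_{ji}=1$, then $\partial Q_{ij}/\partial v=\ell_{ji}$. Given $r_i$, put
$$r_j=-Q_{ij}(r_i,0)/\ell_{ji}.\tag{6.4}$$
By (6.3), for each $l$ the equation $\nabla_l(r_i)=\delta_{li}$ implies $\nabla_l(r_j)=\delta_{lj}$.

*Proof of Theorem 1.3(a).* Suppose first that $d_{ij}=m\ge2$ for some $i,j$. Let $r$ be the coefficient of $u^{m-1}$ in $Q_{ij}$. By (6.3), $r_i=-r/(m\ell_{ij})$ satisfies (6.2). Every other vertex is reached from $i$ along edges to which (6.4) applies. So $\mathcal K$ is dotted.

Suppose next that the datum is simply-laced and $0\in\Lambda$. Apply Proposition 6.1 and the spanning theorem to $\widetilde{\mathcal K}$. They show that $\mathrm{END}^2_{\widetilde{\mathcal K}}(1_0)$ is spanned by $\widetilde R^2$ and the bubbles of degree 2.

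At the weight $0$ these bubbles carry no dots. They are composites of cups and caps, which have lowest degree and so lie in $\mathcal K$. Hence $-t_i=r_i+f_i$ with $r_i\in\widetilde R$ and $f_i\in A_0$. These $r_i$ satisfy (6.2), so $\mathcal K$ is again dotted.

In both cases, Proposition 6.1 completes the proof. ∎

### 6.3 The 2-categories $\dot{\mathcal U}_R^\nabla$

Now let the datum be simply-laced, and let $0\notin\Lambda$. Take $Q_{ij}=u-v$ for adjacent $i<j$, and $Q_{ij}=1$ for distinct nonadjacent $i,j$. By nondegeneracy, $\dot{\mathcal U}_R(Q)$ is a categorification with Grothendieck ring $\dot{\mathbf U}$ for every graded ring $R$.

Let $\nabla$ be a $\Bbbk$-linear derivation of $R$ of degree $-2$. Set
$$\nabla(x)=1,\qquad\nabla(\psi)=\nabla(\eta)=\nabla(\varepsilon)=0.$$
These rules respect (2.2)–(2.4) and the zigzag identities. They extend to the inverses of (2.5) by $\nabla(f^{-1})=-f^{-1}\nabla(f)f^{-1}$. So they define a derivation for both compositions.

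Take the 2-category of words and of 2-morphisms killed by $\nabla$. Adding shifts, sums and summands gives $\dot{\mathcal U}_R^\nabla$.

**Proposition 6.2.** *The 2-category $\dot{\mathcal U}_R^\nabla$ is a categorification with Grothendieck ring $\dot{\mathbf U}$. In it,*
$$\operatorname{gdim}\mathrm{END}(1_\lambda)=(1-q^2)\,\pi\cdot\operatorname{gdim}R.$$

*Proof.* All four cups and caps have lowest degree in their HOM spaces. So $\nabla$ kills them, and (C2) holds.

Given $\lambda$, choose $i$ with $n=|\lambda_i|\neq0$. For one orientation, the $i$-labelled loop with $n-1$ dots is a nonzero scalar. Applying $\nabla$ to the loop with $n$ dots gives $n$ times this scalar. So there is $t\in\mathrm{END}^2(1_\lambda)$ with $\nabla(t)=1$.

For degree reasons, $\nabla$ is locally nilpotent. Taylor's formula gives
$$\mathrm{HOM}(X,Y)=\mathrm{HOM}(X,Y)^\nabla\otimes\Bbbk[t].$$
Thus the invariants map isomorphically onto $\mathrm{HOM}(X,Y)/(t)$. This proves (C3) and the dimension formula.

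It also shows that the inclusion into $\dot{\mathcal U}_R(Q)$ is an isomorphism on the quotient categories used in the proof of Corollary 1.2. Hence it induces an isomorphism of Grothendieck rings. ∎

*Proof of Theorem 1.3(b).* Let $\mathcal K$ be a categorification, and fix a vertex $o\in I$. Let $\mathcal K_1\subset\widetilde{\mathcal K}$ be the categorification obtained by adjoining only $t_o$.

Put $r_o=0$, and define the other $r_j$ by (6.4), moving away from $o$ along the tree. Then $\nabla_l(r_j)=\delta_{lj}$ for all $l\ne o$. So the dots $x-r_j$ lie in $\mathcal K_1$, and $\mathcal K_1$ is dotted.

For these dots, (6.4) shows that $Q_{ij}$ has no constant term when $i,j$ are adjacent. Rescale the crossings, and the dots with labels other than $o$, so that $Q$ becomes the choice made above. By Proposition 6.1, $\mathcal K_1\simeq\dot{\mathcal U}_R(Q)$, where $R$ is the ring of scalars of $\mathcal K_1$.

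The derivation $\nabla=\nabla_o$ preserves $R$ and kills $\psi$, $\eta$ and $\varepsilon$. It sends the dots labelled $o$ to 1. For adjacent labels it kills $\psi^2=\pm(x_1-x_2)$, so it sends every dot to 1. Its kernel is $\mathcal K$. Hence $\mathcal K\simeq\dot{\mathcal U}_R^\nabla$.

The converse is Proposition 6.2. ∎

*Proof of Corollary 1.4.* In case (a) of Theorem 1.3, $\mathcal K$ is dotted. If $\operatorname{gdim}A_\lambda=\pi$, then Proposition 6.1 gives $R=\Bbbk$. So $Q_{ij}=\ell_{ij}u^{d_{ij}}+\ell_{ji}v^{d_{ji}}$ for adjacent $i,j$. Rescale the dots and crossings along the tree, starting at the short end of the multiple edge if there is one. This makes every $\ell_{ij}$ equal to 1, so $\mathcal K\simeq\dot{\mathcal U}$.

In case (b), take $R=\Bbbk[z]$ with $\deg z=2$ and $\nabla(z)=0$. By Proposition 6.2, $\dot{\mathcal U}^\nabla_R$ has $\operatorname{gdim}\mathrm{END}(1_\lambda)=\pi$. Its ring of scalars contains $z$. The ring of scalars of $\dot{\mathcal U}$ is $\Bbbk$, by Proposition 6.1. So the two are not equivalent. ∎

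**Remark 6.3.** The choice $R=\Bbbk[z]$ with $\nabla(z)=1$ recovers $\dot{\mathcal U}$, with dots $x-z$. The choice $R=\Bbbk$ gives the smallest categorification in case (b), with $\operatorname{gdim}\mathrm{END}(1_\lambda)=(1-q^2)\pi$. By Proposition 6.1 it is not dotted. For $\mathfrak{sl}_2$ on odd weights it has $\mathrm{END}^2(1_\lambda)=0$, so it also has no element $\theta$ of the kind used in [Ca].
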